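\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defini}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathbf{SL}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\KK}{\mathbb K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bS}{\mathbf S}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\fa}{\mathfrak a}
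\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dev}{dev}

\title[Rates of convergence of measures]{Rates of convergence of measures on compactifications of locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Daw, Gorodnik and Ullmo conjectured, and later proved with Li, that limits of homogeneous probability measures on the maximal Satake compactification of an arithmetic locally symmetric space are homogeneous. We determine the speed of this convergence, up to the value of an exponent, for every arithmetic lattice and every limit. On the Borel--Serre compactification, the distance to the limit is bounded above and below by powers of an explicit quantity. For congruence lattices the upper bound is uniform, and the compact set of homogeneous measures has finite Minkowski dimension. We also obtain an estimate valid on every algebraic compactification of a Shimura variety.
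\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivations}
Ratner's theorems \cite{Ra} show that measures invariant under unipotent flows are very rigid. Combining them with the linearisation method of Dani and Margulis \cite{DM}, Mozes and Shah \cite{MS} proved that, if ergodic measures of this kind converge to a probability measure, then the limit is carried by a single closed orbit. Their theorem says nothing about sequences whose mass escapes to infinity.

Daw, Gorodnik and Ullmo \cite{DGU} proposed to follow such sequences to the boundary. Let $\bG$ be a semisimple group over $\QQ$, let $K$ be a maximal compact subgroup of $G:=\bG(\RR)^+$, and let $\Gamma\subset\bG(\QQ)\cap G$ be arithmetic. Put $X:=G/K$ and $S:=\Gamma\backslash X$. A connected $\QQ$-group is \emph{of type $\cH$} if its radical is unipotent and its semisimple quotient has no compact $\QQ$-simple factor. Each orbit in $X$ of such a subgroup of $\bG$ yields a \emph{homogeneous} probability measure on $S$. The conjecture of \cite{DGU} is that every limit of these measures on the maximal Satake compactification is a homogeneous measure on one boundary component. It was proved there in $\QQ$-rank at most one, for $\SL_3(\ZZ)$, for products of modular curves, and for some special sequences. The general case was settled by the same authors with Li \cite{DGUL}. Zhang \cite{Zh} formulated the result on the Borel--Serre compactification, and extended it to translates of a fixed group without rational characters.

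None of these works gives a rate of convergence. Without escape of mass, polynomial rates are known for closed orbits of semisimple groups, under hypotheses on the centraliser or on the ambient space \cite{EMV,EMMV,ELMW}. For unipotent groups, the known cases include horospherical orbits, nilmanifolds \cite{GT}, $\SL_2(\RR)\ltimes\RR^2$ \cite{St}, certain groups of rank at most two \cite{LMW,Ya,LMWY}, and products of copies of $\SL_2$ \cite{LMY}.

The purpose of this paper is to prove the conjecture with a polynomial rate, with no restriction on $\bG$, on $\Gamma$, on the groups of type $\cH$, or on the boundary component, and to show that the rate cannot be better than polynomial.

\subsection{Overview of the results}
Let $\overline X=\coprod_{\bP}e(\bP)$ be the partial compactification of Borel and Serre, and let $\overline S:=\Gamma\backslash\overline X$. Fix a $\Gamma$-invariant Riemannian metric $d$ on the manifold with corners $\overline X$. Weak convergence of probability measures on $\overline S$ is metrised by
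\[
D(\mu,\nu):=\sup\{|\mu(f)-\nu(f)|: f\text{ is $1$-Lipschitz}\}.
\]
A \emph{homogeneous pair} $(\bH,x)$ consists of a point $x$ of some face $e(\bP)$ and a subgroup $\bH\subset\bP$ of type $\cH$. We denote by $\mu_{\bH,x}$ the image in $\overline S$, under $h\mapsto hx$, of the invariant probability measure $\mu_\bH$ on $(\Gamma\cap H)\backslash H$. Fix $\bG\subset\SL_N$ with $\Gamma\subset\SL_N(\ZZ)$, and let $\Ht(\bH)$ be the height of the Lie algebra of $\bH$ as a rational subspace. For $\bH\subset\bL$, put
\[
\Theta(\bH,\bL):=\min\{\Ht(\bM):\bH\subset\bM\subsetneq\bL,\ \bM\text{ of type }\cH\}\in[1,\infty].
\]

\begin{teo}\label{main}
Let $\Gamma$ be any arithmetic subgroup.
\begin{enumerate}
\item[(i)] Every sequence of homogeneous measures on $S$ has a subsequence which can be written as $(\mu_{\bH_n,x_n})$ where, for some homogeneous pair $(\bL,x)$,
\[
\bH_n\subset\bL,\qquad x_n\to x,\qquad\Theta(\bH_n,\bL)\to\infty.
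\]
\item[(ii)] For every homogeneous pair $(\bL,x)$, there are $A\geq1$ and a neighbourhood $\mathcal U$ of $x$ in $\overline X$ such that, for all $y\in\mathcal U$ and all $\bH\subset\bL$ of type $\cH$,
\[
\frac1A\Big(d(y,Lx)+\frac1{\Theta(\bH,\bL)^{A}}\Big)\leq D(\mu_{\bH,y},\mu_{\bL,x})\leq A\Big(d(y,Lx)+\frac1{\Theta(\bH,\bL)}\Big)^{1/A}.
\]
\end{enumerate}
\end{teo}

Part (i) is essentially contained in \cite{DGUL}; the new statement is (ii). The space $\overline S$ maps continuously onto the maximal Satake and Baily--Borel compactifications \cite[III.15]{BJ}, and these maps preserve homogeneous measures. Hence the theorem implies the conjectures of \cite{DGU}, and its upper bound applies there to all functions with Lipschitz pullback.

For congruence subgroups, the constants can be controlled as the limit varies. Fix a finite set $\mathcal E$ of parabolic subgroups which meets every $\Gamma$-conjugacy class and is closed under passing to larger parabolic subgroups. Each face $e(\bP)$ is the orbit of a base point $x_\bP$ under the group $H_\bP$ recalled in Section \ref{sBS}.

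\begin{teo}\label{uniform}
If $\Gamma$ is a congruence subgroup, there is $A\geq1$ such that the following hold for every $T\geq2$.
\begin{enumerate}
\item[(i)] Every homogeneous measure $\mu_{\bH,y}$ on $S$ is within $1/T$ of some $\mu_{\bL,px_\bP}$, where $\bP\in\mathcal E$, $p\in H_\bP$, the group $\bL$ contains a $\Gamma$-conjugate of $\bH$, and $\Ht(\bL),\|p\|\leq T^A$.
\item[(ii)] The set of all homogeneous measures on $\overline S$ can be covered by $T^A$ balls of radius $1/T$.
\end{enumerate}
\end{teo}

Some compactifications, such as the toroidal ones, need not be quotients of $\overline S$. Call a bounded map $\iota:S\to\RR^e$ \emph{tame} if its lifts to Siegel sets are definable in an o-minimal structure. By \cite{KUY}, the inclusion of a Shimura variety in any projective compactification is tame.

\begin{teo}\label{tame}
Let $\iota$ be tame. In the situation of Theorem \ref{main} (ii), there is $A\geq1$ such that, uniformly in $\bH$ and in $y\in\mathcal U\cap X$,
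\[
D(\iota_*\mu_{\bH,y},\iota_*\mu_{\bL,y})\leq A\,\Theta(\bH,\bL)^{-1/A}.
\]
\end{teo}

Our method gives no numerical value for the exponents. We also do not know whether Theorem \ref{uniform} holds for non-congruence lattices; the hypothesis is used only to obtain a spectral gap which is uniform in $\bL$.

Section \ref{s2} collects standard facts. Since the theorems require an effective form of the Mozes--Shah theorem for all groups of type $\cH$, much of the paper is devoted to proving one (Theorem \ref{interior}). In Section \ref{s3}, we set up a language which keeps track of polynomial losses. Sections \ref{s4} and \ref{s5} treat ergodicity and the avoidance of singular sets; the latter is a variant of \cite{DM,LMMS}.

As in \cite{LMW}, the spectral gap reduces equidistribution to showing that a trajectory cannot spend much time in a set of polynomially small measure. We prove this without projection theorems. In Section \ref{s6}, we use the shearing of nearby orbits, following Ratner and Margulis--Tomanov \cite{MT}. The ergodic theorem is replaced by a choice of scales, in the spirit of Tao's entropy decrement argument \cite{Ta}. Section \ref{s7} treats flows which come from an $\fsl_2$-triple, by a counting version of the entropy inequality of \cite{MT} and a closing lemma. Section \ref{s8} treats the general case, and Section \ref{s9} deduces the rate for closed orbits. In Section \ref{s10}, we pass to the boundary and prove the three theorems.

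\section{Preliminaries}\label{s2}

\subsection{Conventions}
As in \cite{DGU}, boldface letters denote algebraic groups, Roman letters the identity components of their real points, and gothic letters their Lie algebras. Matrices and tensors carry the Euclidean norm, and subgroups of $\SL_N(\RR)$ carry the associated left-invariant Riemannian metric. For a rational subspace $\fm\subset\fsl_N$, we let $v_\fm$ be a primitive integral vector in $\wedge^{\dim\fm}\fm$, so that the height of $\fm$ is $\|v_\fm\|$. The \emph{density} of a subset is its relative volume.

Subgroups of $\SL_N$ of type $\cH$ have bounded degree and no characters. Their rational ideals are the Lie algebras of normal subgroups, and these subgroups and their quotients are of type $\cH$. Every $\QQ$-group $\bM$ has a largest subgroup $\bM^\cH$ of type $\cH$. It is generated by the unipotent radical and the non-compact $\QQ$-simple factors of a Levi subgroup.

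We write $\sys(g)$ for the length of a shortest non-zero vector of $g^{-1}\ZZ^N$. If $\sys(g)\geq1/R$ and $R\geq2$, then $\|\gamma g\|\leq R^{O(1)}$ for some $\gamma\in\SL_N(\ZZ)$.

\subsection{The Borel--Serre compactification}\label{sBS}
We refer to \cite[III.9]{BJ} and \cite{BS}. Let $P=N_\bP M_\bP A_\bP$ be the rational Langlands decomposition. The group $H_\bP:=N_\bP M_\bP$ comes from a $\QQ$-group $\bH_\bP$, which contains $\bP^\cH$. The inverses of the simple roots identify $A_\bP$ with an open orthant. We denote the closed orthant by $\overline A_\bP$, and we put $|a|:=\max\alpha(a)^{-1}$, with $|a|=0$ if $\bP=\bG$.

The corner $X(\bP)=\coprod_{\bQ\supset\bP}e(\bQ)$ is open in $\overline X$ and is identified with $e(\bP)\times\overline A_\bP$. We write its points as $[p,a]$, with $p\in H_\bP$. Thus $[p,a]=paK$ if $a\in A_\bP$, and $[p,a]=px_\bP$ if $|a|=0$. The group $H_\bP$ acts on the first coordinate.

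\begin{lem}\label{distortion}
There is $A$ such that, for $R\geq2$, the derivative of $(p,a)\mapsto[p,a]$ has norm at most $R^A$ wherever $\sys(p)\geq1/R$ and $|a|\leq R^{-A}$.
\end{lem}

\begin{proof}
By reduction theory for $\bH_\bP$, we have $p=\gamma\omega bk$, with $\gamma\in\Gamma\cap H_\bP$ and $k\in K\cap H_\bP$. Here, for one of finitely many minimal parabolic subgroups $\bP_0\subset\bP$, the element $\omega$ lies in a compact subset of $H_{\bP_0}$, and $b\in A_{\bP_0}\cap H_\bP$. The simple roots which are trivial on $A_\bP$ are bounded below on $b$, and $\|b\|\leq R^{O(1)}$. By invariance of the metrics, we may take $\gamma=1$. In $X(\bP_0)$, our point is $[\omega,ba]$, and $|ba|$ is bounded if $A$ is large. So it stays in a compact subset of $X(\bP_0)$, where $d$ is comparable to a product metric. The derivatives of its coordinates are bounded by a power of $\|b\|$.
\end{proof}

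\subsection{Polynomials}\label{spoly}
Let $\phi$ be a polynomial map of bounded degree on a Euclidean unit ball $B$. The \emph{Remez inequality} \cite{BG} states that $\sup_B\|\phi\|\ll\theta^{-O(1)}\sup_{B'}\|\phi\|$ whenever $B'\subset B$ has density $\theta$. By equivalence of norms, the coefficients of $\phi$ are $\ll\sup_B\|\phi\|$; we call this the \emph{Markov inequality}. We also use the \emph{covering bound} \cite[Chapter 5]{YC}: the $e$-dimensional members of a semialgebraic, or definable, family of subsets of $B$ can be covered by $O(\delta^{-e})$ balls of radius $\delta\leq1$.

\subsection{Unipotent flows}\label{sflows}
Let $x_t=x\exp(tE)$, with $E$ nilpotent and $t$ in an interval $I$. Suppose that $\sup_I\|x_t^{-1}w\|\geq1$ for every non-zero $w\in\wedge^i\ZZ^N$ and every $i$. Then, by \cite[Theorem 5.2]{KM1},
\begin{equation}\label{nondiv}
|\{t\in I:\sys(x_t)<\epsilon\}|\ll\epsilon^\kappa|I|,
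\end{equation}
where $\kappa>0$ and the implied constant depend only on $N$.

\begin{lem}\label{periodic}
Let $\bH\subset\SL_N$ be of type $\cH$, and let $\Lambda$ have finite index in $H\cap\SL_N(\ZZ)$. There is a nilpotent $E\in\mathfrak h$ such that $(\Lambda\exp(tE))_{t\geq0}$ is equidistributed in $\Lambda\backslash H$. In any rational representation, a rational vector killed by $E$ is fixed by $\bH$. Moreover, $\mu_\bH\{\sys<\epsilon\}\ll_N\epsilon^\kappa$.
\end{lem}

\begin{proof}
Some unipotent one-parameter subgroup acts ergodically (see \cite[proof of Theorem 2.9]{DGU} and \cite[Lemma 2.3]{MS}), and we conjugate it by a Birkhoff generic point. If $Ev=0$, then $Hv$ lies in the discrete set $\Lambda v$, so $Hv=\{v\}$. Therefore (\ref{nondiv}) applies on all long intervals.
\end{proof}

\subsection{Spectral gaps}\label{sgap}
Let $\bS$ be simply connected and almost $\QQ$-simple, with $\bS(\RR)$ non-compact. We say that an arithmetic subgroup $\Lambda$ has \emph{gap $q$} if the $q$-th tensor power of $L^2_0(\Lambda\backslash\bS(\RR))$ is tempered. By property $(\tau)$, completed by Clozel \cite{Cl}, congruence subgroups have a gap depending only on $\dim\bS$; see \cite[Section 6.7]{EMV}. By \cite[Lemma 3.1]{KM2}, it follows that every arithmetic subgroup has some gap.

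\section{Moderate groups}\label{s3}

\subsection{Moderate numbers}
All our estimates lose fixed powers of a large parameter. To avoid following the exponents, we work in an ultrapower; see \cite{Go}. Fix a non-principal ultrafilter on $\NN$. An \emph{internal} object is a sequence of ordinary objects, and a statement about it holds if it holds for almost all terms. Constant sequences are called \emph{standard}. Until the end of Section \ref{s8}, numbers, functions, measures and Borel sets are internal. Dimensions, degrees, implied constants and indices such as $i,j,n,r,s$ are standard unless we say otherwise.

Fix an infinite integer $T$. A number $t$ is \emph{moderate} if $|t|\leq T^n$ for some $n$, and \emph{huge} otherwise. It is \emph{negligible}, written $t\approx0$, if $|t|\leq T^{-n}$ for all $n$. It is \emph{substantial} if $t\geq T^{-o(1)}$, that is, if $t\geq T^{-1/n}$ for all $n$.

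We often use \emph{overspill}: a sequence of internal objects indexed by standard $n$ extends to an internal sequence, and an internal property which holds for all large standard $n$ also holds for all small enough infinite $n$. In particular, the supremum of an internal set of moderate, negligible, or $T^{o(1)}$ numbers is of the same kind. Also, an internal property of all huge numbers holds for some moderate number.

The quotients of moderate integers form a field $F$, which is algebraically closed in the field of internal rationals. Choose a maximal subfield $\KK\supset F$ of the ring of moderate real numbers. This ring is a convex valuation ring in a real closed field. Hence $\KK$ is real closed, and each moderate $t$ has a unique \emph{reduction} $\bar t\in\KK$ with $\bar t\approx t$.

Objects over $F$ or $\KK$ may be viewed as internal objects over $\QQ$ or $\RR$. Non-zero elements of $\KK$ are neither huge nor negligible. Thus morphisms over $\KK$ have moderate coefficients, and injective linear maps over $\KK$ shrink vectors by at most a moderate factor. Exponents $O(1)$ may depend on objects over $\KK$ which have already been fixed.

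A group of type $\cH$ is defined over $F$ if and only if its height is moderate. If $\bM$ is defined over $F$, then so is $\bM^\cH$, since $F$-simple groups remain simple over the internal rationals. By Chevalley's theorem over $F$, an $F$-group of type $\cH$ is the stabiliser of a moderate integral vector in a standard representation of $\SL_N$. In ordinary terms, every $\bM$ of type $\cH$ is the stabiliser of an integral vector $w_\bM$, in one of finitely many representations, with
\begin{equation}\label{chev}
\|w_\bM\|\ll\Ht(\bM)^{O(1)}.
\end{equation}

\begin{lem}\label{local}
Let $\bL$ be a connected group over $\KK$.
\begin{enumerate}
\item[(i)] Let $\fm$ be the Lie algebra of the stabiliser of a $\KK$-subspace $\ell$ in a representation over $\KK$. There is $n$ such that every $g\in L$ with $\|g-1\|\leq T^{-n}$ is within $T^nd(g\ell,\ell)$ of $\exp\zeta$, for some $\zeta\in\fm$ with $\|\zeta\|\leq1$.
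\item[(ii)] Let $\phi\neq0$ be a regular function on $\bL$ over $\KK$. If $R$ is moderate and $\eta\approx0$, then $\{x\in L:\|x\|\leq R,\ |\phi(x)|\leq\eta\}$ has negligible volume.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), write $g=\exp\xi\exp\zeta$ with $\xi\perp\fm$. The differential of the orbit map is injective on $\fm^\perp$, so Taylor's formula gives $d(g\ell,\ell)\geq T^{-O(1)}\|\xi\|$. For (ii), the reduction of each point of the set is a zero of $\phi$. So the set lies in a negligible neighbourhood of a proper subvariety, and the covering bound applies.
\end{proof}

\subsection{Admissible pairs}

\begin{defini}
An \emph{admissible pair} consists of a simply connected $F$-group $\bL\subset\SL_N$ of type $\cH$ and a subgroup $\Lambda$ of moderate index in $\bL(\ZZ)$, subject to the following condition. For some Levi decomposition $\bL=\bN\rtimes\bS$ over $F$, with almost $F$-simple factors $\bS_i$, each $\Lambda\cap\bS_i(\RR)$ has a standard gap.
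\end{defini}

We put $Y:=\Lambda\backslash L$, with invariant probability measure $m$, and we let $|y|$ be the least norm of a representative in $L$ of $y\in Y$. A \emph{test function} is a function on $Y$ whose supremum and Lipschitz constant are moderate. We denote by $\bC$ the centre of $\bN$.

\begin{lem}\label{inherit}
The Riemannian volume of $Y$ is moderate. If $\bQ$ is a connected normal $F$-subgroup, then $(\bQ,\Lambda\cap Q)$ is admissible. For a suitable embedding over $F$, so is $\bL/\bQ$ with the image of $\Lambda$.
\end{lem}

\begin{proof}
By Lemma \ref{periodic}, half of $Y$ has $\sys\geq1/T$. Modulo $\SL_N(\ZZ)$, this region is covered by moderately many balls of radius $T^{-n}$ in $\SL_N(\RR)$, with moderate centres. Suppose that $\gamma x$ and $\gamma'x'$ lie in the same ball, with $x,x'\in L$. For large $n$, the integral vectors $\gamma w_\bL=\gamma xw_\bL$ and $\gamma'w_\bL$ are equal, so $\gamma^{-1}\gamma'\in\bL(\ZZ)$. Thus half of $Y$ is covered by moderately many unit balls.

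The groups $\bQ$ and $\bL/\bQ$ are simply connected, and have Levi subgroups which are products of some of the $\bS_i$. So they inherit the gap condition, and $\bQ$ clearly inherits the condition on the index. Embed $\bL/\bQ$ in $\SL_{N'}$ over $F$. The images of the elements of $\Lambda$ have a common moderate denominator, so they preserve a lattice with a basis over $F$. We take this lattice to be $\ZZ^{N'}$. The image of $\Lambda$ has moderate covolume, because the image of a small ball of $Y$ has non-negligible measure. The covolume of $(\bL/\bQ)(\ZZ)$ is not negligible, so the index is moderate.
\end{proof}

For a test function $f$, we let $f^Q(\Lambda x)$ be the mean of $f(\Lambda qx)$ over $q\in(\Lambda\cap Q)\backslash Q$. Since $\bQ(\RR)$ is connected, this is a test function for the quotient pair, and $m(f^Q)=m(f)$.

\subsection{Generic trajectories}
A \emph{trajectory} is a curve $x_t=x\exp(tE)$, where $x\in L$ is moderate, $E\in\fl$ is nilpotent, and $t$ runs over a bounded interval $I\ni0$. It is \emph{generic} if $\sup_I\|x_t^{-1}v\|$ is huge for every vector $v$ over $F$, in every representation over $F$, which is not fixed by $\bL$. Its image in a quotient of $\bL$ is then generic as well.

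\begin{teo}\label{flow}
For every admissible pair, generic trajectory and test function,
\[
\frac1{|I|}\int_If(\Lambda x_t)\,dt\approx m(f).
\]
\end{teo}

Given a moderate nilpotent $E$, we call a point $\Lambda x$, with $x$ moderate, \emph{Diophantine} if no non-zero linear form on $\fl$ over $F$ is negligible at $\Ad(x)E$. In that case, the trajectory through $x$ is generic whenever $|I|$ is huge. Indeed, if $v$ is not fixed, the derivative of $x_t^{-1}v$ at $0$ is not negligible, and we apply the Markov inequality.

\section{Ergodicity}\label{s4}

We write $\pi(g)f(y):=f(yg)$ and, for $\xi\in\fl$,
\[
\Av^\xi_Rf:=\frac1{2R}\int_{-R}^R\pi(\exp t\xi)f\,dt.
\]
Integration by parts gives
\begin{equation}\label{cobound}
f=\Av^\xi_Rf+\xi f_1,
\end{equation}
where $f_1$ is the integral of the same translates against a weight bounded by $1$. We call $f$ \emph{smooth} if all its derivatives of standard order have moderate supremum. By convolution, a test function is within $T^{-n}$ of a smooth function, for any $n$.

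\begin{prop}\label{ergodic}
Let $E\in\fl(\KK)$ be nilpotent and contained in no proper $F$-ideal. Then $\|\Av_R^Ef-m(f)\|_2\approx0$ for every test function $f$ and every huge $R$.
\end{prop}

Suppose first that $\bL$ is semisimple. By the Jacobson--Morozov theorem, $E$ comes from a homomorphism $\SL_2\to\bL$ over $\KK$, which is non-trivial in each $\bS_i$. So $L^2_0(Y)$ embeds in a finite sum of representations of $\SL_2(\RR)$ whose $q$-th tensor powers are tempered, with $q$ standard. By \cite{CHH}, a smooth $f$ of mean zero satisfies
\begin{equation}\label{decay}
|\langle\pi(\exp tE)f,f\rangle|\leq T^{O(1)}(1+|t|)^{-1/2q}.
\end{equation}
This proves the proposition in this case. For the general case, we need two lemmas.

\begin{lem}[Cf. \cite{MSGT}]\label{heights}
If $R$ is huge, then $m\{|y|>R\}\approx0$. There is a standard $c_0$ such that $\sys(y)\geq1/T$ implies $|y|\leq T^{c_0}$.
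\end{lem}

\begin{proof}
Suppose that $\bL$ is semisimple, and choose $E$ as above. By Lemma \ref{inherit}, there is a test function $f$ of mean $1$ supported in the unit ball about $\Lambda$. For a suitable huge $R'$, the function $\Av^E_{R'}f$ vanishes on $\{|y|>R\}$, and it is negligibly close to $1$ in $L^2$. This proves the first claim. In general, $\Lambda$ contains the exponentials of moderate multiples of a Mal'cev basis of $\fn$. So $\Lambda\cap\bN(\RR)$ has a moderate fundamental domain, and the claim follows from that for $(\bS,\Lambda\cap\bS(\RR))$.

If $\sys(y)\geq1/T$, the unit ball about $y$ has non-negligible measure. It therefore meets $\{|y|\leq R\}$ for every huge $R$, and we conclude by overspill.
\end{proof}

\begin{lem}\label{torus}
Let $\xi\in\fc(\KK)$, and let $\fc'\subset\fc$ be the smallest $F$-ideal of $\fl$ containing it. Then $\|\Av^\xi_Rf-f^{C'}\|_2\approx0$ for every test function $f$ and every huge $R$.
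\end{lem}

\begin{proof}
Fix $n$. Outside a set of measure $T^{-n}$, the points of $Y$ have representatives $x$ with $\|x\|\leq T^{n'}$. The function $c\mapsto f(\Lambda cx)$, on the torus $(\Lambda\cap C')\backslash C'$, is within $T^{-n}$ of a trigonometric polynomial with moderate frequencies and coefficients. On this torus, the flow has direction $\Ad(x)\xi$. For a moderate frequency $\omega\neq0$, the function $x\mapsto\omega(\Ad(x)\xi)$ is non-zero, by the minimality of $\fc'$. By Lemma \ref{local} (ii), outside a negligible set of $x$, all these moderately many functions exceed $R^{-1/2}$ in absolute value. Then every non-constant term has negligible average.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ergodic}]
Say that a nilpotent $\xi\in\fl(\KK)$ is \emph{ergodic} on a closed invariant subspace of $L^2(Y)$ if $\|\Av^\xi_Rf\|_2\approx0$ for all smooth $f$ in it and all huge $R$. We use the following form of the Mautner phenomenon.

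$(*)$ \emph{If $\xi'=[\xi,\zeta]$, with $\zeta\in\fl(\KK)$, commutes with $\xi$ and is ergodic, then $\xi$ is ergodic.}

Indeed, by (\ref{cobound}) and overspill, $f$ is within $T^{-n}$ of $\xi'f_1$ in $L^2$, for some smooth $f_1$. Put $u:=\pi(\exp t\xi)$. Since $u\zeta=(\zeta+t\xi')u$, we have
\[
t\langle u\xi'f_1,f_2\rangle=\langle u\zeta f_1,f_2\rangle+\langle uf_1,\zeta f_2\rangle.
\]
For $f_2=\xi'f_1$, the right side has a moderate bound independent of $t$. This proves $(*)$.

We now argue by induction on $\dim\bL$, with $f$ smooth and $\bN\neq1$. If $[E,\fc]\neq0$, there is $\zeta\in\fc(\KK)$ such that $[E,\zeta]$ is non-zero and commutes with $E$. Let $\fc'$ be the $F$-ideal generated by $[E,\zeta]$. Then Lemma \ref{torus} and $(*)$ deal with $f-f^{C'}$, and induction deals with $f^{C'}$.

If $[E,\fc]=0$, then $\bC$ is central, since its centraliser is a normal $F$-subgroup. By Fourier expansion, we may assume that $f$ transforms under $C$ by a character $\chi$ of moderate frequency. By induction, we may also assume that $\chi\neq1$ and $\dim\bC=1$. On the $\chi$-isotypic subspace, every non-zero element of $\fc(\KK)$ is ergodic. By $(*)$, so is every non-zero element of $\fc_2(\KK)$, where $\fc_2:=\{\xi\in\fn:[\xi,\fn]\subset\fc\}$. If $[E,\fc_2]\neq0$, we apply $(*)$ once more. Otherwise $\fc_2$ is central, so $\fn=\fc$ and $\bL=\bS\times\bC$. On a finite cover, we then have $f=f_0\otimes\chi$. The part of $f_0$ of mean zero is handled by (\ref{decay}). The constant part is handled by the component of $E$ in $\fc$, which is non-zero.
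\end{proof}

\section{Avoiding the singular set}\label{s5}

Let $(x_t)_{t\in I}$ be a generic trajectory with $\|E\|=1$, and let $\fq$ be the smallest $F$-ideal containing $\bar E$. Given $\eta>0$, we call a rational subspace $\fm\subset\fl$ \emph{$R$-close at time $t$} if it does not contain $\fq$ and
\[
\phi_\fm(t):=\big\|\big(x_t^{-1}v_\fm,\ \eta^{-1}E\wedge x_t^{-1}v_\fm\big)\big\|\leq R.
\]
For an ideal, this does not depend on $t$. We allow $\kappa$ to decrease in terms of $N$.

\begin{lem}\label{avoid}
There is $c_1$, depending only on $N$, with the following property. If $R\geq T$ is moderate and no ideal is $R^{c_1}$-close, then, outside a set of $t$ of density $O_N(T^{-\kappa})$, we have $\sys(x_t)\geq1/T$ and no subspace is $R$-close.
\end{lem}

\begin{proof}
Let $I_e(R)$ be the set of $t$ at which $\sys(x_t)<1/T$, or some subspace of dimension at most $e$ is $R$-close. An integral vector $w$ is either fixed by $\bL$, or $\sup_I\|x_t^{-1}w\|$ is huge. Since $0$ is an ideal, (\ref{nondiv}) gives $|I_0(R)|\ll T^{-\kappa}|I|$. It remains to show that, for some $c=c(N)\geq2$,
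\[
|I_e(R)|\leq5|I'|+O(R^{-\kappa}|I|),\qquad\text{where }I':=I_{e-1}(R^c).
\]

Consider the components $J$ of the sets $\{t\in I:\phi_\fm(t)\leq R^2\}$, for all $\fm\not\supset\fq$ of dimension $e$ which are not ideals. Genericity gives $\sup_J\phi_\fm=R^2$. By the Remez inequality, $\{\phi_\fm\leq R\}$ has density $O(R^{-\kappa})$ in $J$.

Suppose that $\sys(x_t)\geq1/T$ and that $\fm\neq\fm'$ are both $R^2$-close at $t$. Choose $\gamma\in\SL_N(\ZZ)$ with $\|\gamma x_t\|\leq T^{O(1)}$. Then $\gamma\fm$, $\gamma\fm'$ and their intersection have height $R^{O(1)}$. By Cramer's rule, the distance from a vector to the intersection is at most $R^{O(1)}$ times the sum of its distances to the two subspaces. So $\fm\cap\fm'$ is $R^c$-close at $t$. Hence the intervals $J$ are disjoint outside $I'$. Those which have at most half their length in $I'$ have total length at most $2|I|$. The union of the others has measure at most $4|I'|$.
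\end{proof}

\begin{cor}\label{good}
Outside a set of $t$ of density at most $T^{-\kappa/2}$, the point $\Lambda x_t$ has a representative $x\in L$ with $\|x\|\leq T^{c_0}$, and the following hold.
\begin{enumerate}
\item[(i)] A linear form over $F$ which is negligible at $\Ad(x)E$ vanishes on $\fq$.
\item[(ii)] Suppose that $\fq=\fl$ and that $E$ belongs to an $\fsl_2$-triple in $\fl(\KK)$. Then
\begin{equation}\label{dioph}
|\omega(\Ad(x)E)|\geq(T\|\omega\|)^{-c_2}
\end{equation}
for every moderate integral linear form $\omega$ on $\fsl_N$ which does not vanish on $\fl$. Here $c_2$ depends only on $\bL$, $\Lambda$ and $E$.
\end{enumerate}
\end{cor}

\begin{proof}
For $R=T^n$, the hypothesis of the lemma holds for every negligible $\eta$, by the definition of $\fq$. So it holds for some non-negligible $\eta_n$. In case (ii), $\fl$ is perfect. Every proper rational ideal then lies in the kernel of one of the projections to the $\mathfrak s_i$, and so is at distance at least $T^{-O(1)}$ from $E$. In that case we may take $\eta_n=T^{-c_1n-O(1)}$.

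By overspill, we can remove the exceptional sets for all $n$ up to a small infinite integer. Lemma \ref{heights} provides $x$. The contraction $\omega\lrcorner v_\fl$ is a non-zero integer multiple of $v_{\fl\cap\ker\omega}$, and $\xi\wedge(\omega\lrcorner v_\fl)=\omega(\xi)v_\fl$ for $\xi\in\fl$. Therefore, if $\omega$ does not vanish on $\fq$ and $\|\omega\|\leq T^{n-O(1)}$, then $|\omega(\Ad(x)E)|\geq T^{-O(1)}\eta_n$. Both claims follow.
\end{proof}

\section{Shearing}\label{s6}

\subsection{Balls}\label{sballs}
Fix a nilpotent $E\in\fl(\KK)$ of norm $1$, and put $u_t:=\exp(tE)$ and $U:=\{u_t\}$. Let $a\in\SL_N(\KK)$ be diagonal in some $\KK$-basis, with integer powers of $T$ as eigenvalues. We now compute norms of matrices in this basis, which changes them by a moderate factor, and we put
\[
\|g\|_j:=\|a^jga^{-j}\|.
\]
Let $\bW\subset\SL_N$ be the unipotent group contracted by $g\mapsto aga^{-1}$, and let $\bP^-$ be the opposite parabolic subgroup. We assume that $E\in\fw$. We have $\|\xi\|_{j+1}\leq\|\xi\|_j/T$ for $\xi\in\fw$, whereas $\|p-1\|_j$ is non-decreasing in $j$ for $p\in P^-$. We call $g$ \emph{$j$-bounded} if $\|g\|_j=O(1)$.

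For a $\KK$-group $\bV$ with $U\subset V\subset W\cap L$, put $B_j:=\exp\{\xi\in\fv:\|\xi\|_j\leq1\}$. Conjugation by $a^j$ turns $B_j$ into a unit ball. Hence any set of uniformly $j$-bounded elements of $V$ has volume $\ll\vol B_j$, and there is a smaller ball $B'_j$, of comparable volume, with $(B'_j)^{-1}B'_j\subset B_j$. We also need the Bowen balls
\[
\cB_r(n):=\{g\in L:\|g-1\|_0\leq T^{-n},\ \|g-1\|_r\leq T^{-n}\}.
\]
By convexity, $\cB_r(n)\subset\cB_j(n)$ for $0\leq j\leq r$. For $g\in\cB_j(n)$ and $v\in B_j$, we have
\begin{equation}\label{cell}
gv=wp,\qquad w\in W\text{ $j$-bounded},\qquad p\in P^-,\quad\|p-1\|_j\ll T^{-n}.
\end{equation}

\subsection{Thick sets}
A set $Z\subset Y$ is \emph{$V$-thick at level $n$} if there is a probability measure $\nu$ on $Y$ such that
\[
\nu\{y:d(yv,Z)\leq T^{-n}\}\geq T^{-1/n}\quad\text{for all $v\in V$ with $\|v\|\leq T^n$}.
\]
It is \emph{$V$-thick} if this holds at every standard level. A probability measure is \emph{$V$-invariant} if translation by any moderate element of $V$ changes it negligibly in total variation. For $B\subset V$, the \emph{returns} of $y$ to $Z$ in $B$ are the $v\in B$ with $yv\in Z$.

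\begin{lem}\label{rec}
If $Z$ is $V$-thick, then some negligible neighbourhood of $Z$ has substantial measure for some $V$-invariant measure. For any $V$-invariant $\mu$ and any $Z$, the following hold.
\begin{enumerate}
\item[(i)] Let $B$ be $B_j$, or $\exp([-1,1]\xi)$ with $\xi\in\fv$ moderate, and let $\theta>0$ be non-negligible. The points of $Z$ whose returns to $Z$ have density less than $\theta$ in $B$ form a set of measure $\ll\theta$.
\item[(ii)] If $\mu(Z)$ is substantial, there is $Z^\flat\subset Z$, of at least half its measure, whose points have returns to $Z$ of substantial density in every $B_j$.
\item[(iii)] Let $\phi\geq0$ be moderate. If $\Av^E_\tau\phi\leq\beta$ on $Z$ for all huge $\tau$, then $\int_Z\phi\,d\mu\leq2\beta$, up to a negligible error.
\end{enumerate}
\end{lem}

\begin{proof}
By overspill, $Z$ is thick at an infinite level $n$. We average the translates of $\nu$ over $B_j$, for an infinite $j$ much smaller than $n$. This gives the first claim. For (i), any $y\in Y$ has returns of density $\ll\theta$ in $B'$ to the set in question, and we integrate over $y$. For (ii), we use (i) with $\theta=\epsilon2^{-j}\mu(Z)$, for a small standard $\epsilon$, and overspill. For (iii), choose a huge $\tau$ such that $\mu$ is still negligibly changed by $u_t$ for $|t|\leq\tau$. If the segment $yu_{[0,\tau]}$ contains a point $z\in Z$, then it lies in $zu_{[-\tau,\tau]}$. So the mean of $1_Z\phi$ on every such segment is at most $2\beta$.
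\end{proof}

\subsection{The deviation of two orbits}
Mal'cev coordinates give a polynomial map $\varphi$, over $\KK$, which identifies $\bV\backslash\bW$ with an affine space and satisfies $\varphi(1)=0$. It has a polynomial section $\sigma$. The big cell $\bW\bP^-$ is the set where a left $\bW$-invariant polynomial $\mathsf d$ does not vanish, with $\mathsf d(1)=1$. After replacing $\mathsf d$ by a power,
\[
\Phi(wp):=\mathsf d(p)\varphi(w)
\]
extends to a left $\bV$-invariant polynomial map on $\SL_N$. We define
\[
\dev_j(g):=\sup_{v\in B_j}\|\Phi(gv)\|.
\]
This measures how far the orbits $yV$ and $ygV$ drift apart along $W$. By the Markov inequality, there is a standard $c_3$ such that
\begin{equation}\label{growth}
\dev_{j+1}(g)\leq T^{c_3}\dev_j(g),\qquad\dev_j(g)\leq\|\Phi(g)\|+O(T^{-s}\dev_{j+s}(g)).
\end{equation}
The next result says that, if $V$ cannot be enlarged, then nearby orbits hardly drift apart.

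\begin{prop}\label{shear}
Let $Z_0\subset Y$ be a set on which $|y|$ is moderate. Suppose that $\bV$ is maximal among the $\KK$-groups with $U\subset V\subset W\cap L$ for which $Z_0$ is $V$-thick. Then there are a $V$-invariant measure $\mu$, and a set $Z$ of substantial measure in a negligible neighbourhood of $Z_0$, with the following property for all large $n$.

Let $r\geq2n$, let $y\in Y$, and let $\mathcal G\subset\cB_r(n)$ satisfy $y\mathcal G\subset Z$. Then $\mathcal G$ is covered by $T^{o(1)}$ sets $\{g:\dev_{r-n}(g_i^{-1}g)\leq1\}$, with $g_i\in\mathcal G$.
\end{prop}

\begin{proof}
\emph{Step 1: the set $Z$.} Lemma \ref{rec} gives $\mu$ and a negligible neighbourhood $Z_1$ of $Z_0$ of substantial measure. Put $Z_2:=Z_1^\flat$. For each standard $b$, partition $Z_2$ into a moderate number $M_b$ of \emph{$b$-cells} of diameter at most $T^{-b}$. Let $\theta_{b,j}(y)$ be the density in $B_j$ of the returns of $y$ to its own $b$-cell. By Lemma \ref{rec} (i), $\theta_{b,j}\geq1/(TM_b)$ outside a set of measure $O(1/T)$. We can therefore make one function $\theta_{b,j}$ constant up to a factor $2$, at the cost of dividing the measure by $O(\log T)$. By overspill, there are a set $Z_3\subset Z_2$ of substantial measure and numbers $\theta_{b,j}$ such that
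\begin{equation}\label{regular}
1/(TM_b)\leq\theta_{b,j}\leq\theta_{b,j}(y)\leq2\theta_{b,j}\qquad\text{for all $y\in Z_3$ and all standard $b,j$}.
\end{equation}
We take $Z:=Z_3^\flat$.

\emph{Step 2: reduction to one scale.} We claim that, for some $n$, the following holds for all $j\geq n$ and $y\in Y$. If $g_1,\dots,g_M\in\cB_{j+n}(n)$ satisfy
\begin{equation}\label{family}
yg_i\in Z,\qquad\dev_j(g_i)\leq1,\qquad\dev_j(g_i^{-1}g_{i'})>T^{-c_3}\quad(i<i'),
\end{equation}
then $M\leq T^{o(1)}$.

This implies the proposition for all large $n'$ in place of $n$. Indeed, $\dev_n(g^{-1}g')\leq1$ for all $g,g'\in\mathcal G$. For $n\leq j<r-n'$ and $g_0\in\mathcal G$, apply the claim to $yg_0$ and to a greedily chosen sequence. By (\ref{growth}), the set $\{g\in\mathcal G:\dev_j(g_0^{-1}g)\leq1\}$ is covered by $T^{o(1)}$ sets of the same form with $j+1$ in place of $j$. We repeat this a standard number of times.

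Suppose then that the claim fails for every $n$. We will enlarge $V$. We choose standard parameters in the following order. First, $s$ is large, and $j_1=O(s)$ is a large multiple of $s$. Next, $b$ is arbitrary. Since the lower bound in (\ref{regular}) does not depend on $j$, we can find $j_2\geq j_1$ with
\begin{equation}\label{stable}
\theta_{b,j}\geq T^{-1/b}\theta_{b,j_2}\qquad\text{for all }j\geq j_1.
\end{equation}
Finally, $n$ is large in terms of $s$, $b$ and $j_2$. Take a family (\ref{family}) for which the claim fails, and put $k:=j+s$. Implied constants do not depend on these parameters.

\emph{Step 3: two orbits with many common returns.} We have $\dev_k(g_i)\leq T^{c_3s}$. By (\ref{cell}), for $v\in B_k$ we can write
\begin{equation}\label{timechange}
g_iv=\alpha_i(v)wp,
\end{equation}
where $\alpha_i(v)\in V$ is $k$-bounded, $w\in W$ is $j_1$-bounded, and $\|p-1\|_k\ll T^{-n}$. After changing $w$, we may assume that $\alpha_i(v)$ lies in a fixed net $\mathcal N$ of cardinality $\asymp\vol B_k/\vol B_{j_1}$. If $\alpha_i(v)=\alpha_i(v')$, then $v^{-1}v'$ is $j_1$-bounded. So the fibres of $\alpha_i$ have volume $\ll\vol B_{j_1}$.

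The returns of each $yg_i$ to $Z_3$ have density at least $\theta$ in $B_k$, with $\theta$ substantial. Hence they fill a volume $\gg\theta\vol B_{j_1}$ in the fibres above a subset $\mathcal N_i\subset\mathcal N$ of density $\gg\theta$. As $M\theta$ is infinite, the Cauchy--Schwarz inequality gives $i<i'$ such that $\mathcal N_i\cap\mathcal N_{i'}$ has density $\gg\theta^2$.

Put $y':=yg_i$ and $g:=g_i^{-1}g_{i'}$. Call $v,v'\in B_k$ \emph{partners} if $y'v$ and $y'gv'$ lie in $Z_3$ and $\alpha_i(v)=\alpha_{i'}(v')$. The $v$ which have a partner have substantial density in $B_k$, and so do the $v'$. For partners, (\ref{timechange}) shows that
\[
\psi:=v^{-1}gv'\in L
\]
is $j_2$-bounded, has norm at most $T^{O(s)}$, and is within $T^{O(s)-n}$ of $W$. Since $\Phi(gv')=\Phi(\psi)$, the Remez inequality gives the upper bound in
\begin{equation}\label{size}
T^{s-c_3-1}\leq\dev_k(g)\leq T^{O(s)}.
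\end{equation}
The lower bound follows from (\ref{growth}) and (\ref{family}).

\emph{Step 4: a popular cell.} By (\ref{regular}), the set $y'B_k\cap Z_3$ meets $O(1/\theta_{b,k})$ of the $b$-cells. Cover $B_k$, with bounded overlap, by translates of $B'_{j_2}$. In a substantial proportion of the translates, the $v$ which have a partner have substantial density. By (\ref{regular}) again, for each such translate, the corresponding points $y'v$ meet at least $T^{-o(1)}/\theta_{b,j_2}$ cells. By (\ref{stable}), one cell is met for a proportion at least $T^{-2/b}$ of the translates. Let $z$ be a point of this cell.

In each of these translates, choose one $v$ with $y'v$ in the cell, and a partner $v'$. Since $\psi$ is $j_2$-bounded, the sets $v'B_{j_2}$ have bounded overlap. Identify $(\fv,\|\cdot\|_k)$ with a Euclidean space, and put $\Psi(t):=\Phi(g\exp t)$. The logarithms of the sets $v'B_{j_2}$ form a set $\mathcal T$, of volume at least $T^{-3/b}$, in the ball of radius $2$. For $t\in\mathcal T$ and the corresponding $\psi$, we have
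\begin{equation}\label{near}
d(z\psi,Z_2)\leq T^{O(s)-b},\qquad\|\Phi(\psi v_1)-\Psi(t)\|\leq T^{-b}\quad(v_1\in V,\ \|v_1\|\leq T^b).
\end{equation}
The first bound holds because $y'v\psi\in Z_3$. The second follows from the Markov inequality and (\ref{size}), since $\Phi(\psi v_1)=\Phi(gv'v_1)$ and $k$ is large in terms of $s$, $b$ and $j_2$.

\emph{Step 5: a polynomial family in the normaliser.} Keep $s$ fixed. By overspill, there are $z$, $\Psi$ and $\mathcal T$ as above for an infinite $b$, with each $\psi$ within $T^{-b}$ of $W$. Let $\bW'$ be the normaliser of $\bV$ in $\bW\cap\bL$. Reducing (\ref{near}), we find that $\varphi(\bar\psi v_1)=\bar\Psi(\bar t)$ for all $v_1\in\bV(\KK)$. Therefore $\bar\psi\in\bW'(\KK)$. Consider the polynomial map $\chi:=\sigma\circ\bar\Psi$, which is defined over $\KK$. The equations of $\bW'$, composed with $\chi$, are negligible on $\mathcal T$, which has substantial volume. By the Remez inequality, they vanish identically. Thus $\chi$ takes values in $W'$, and
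\begin{equation}\label{curve}
\text{for each $t\in\mathcal T$, there is a moderate $v\in V$ with $d(z\chi(t)v,Z_2)\approx0$.}
\end{equation}

\emph{Step 6: straightening} (compare \cite{Sh}). Let $\Sigma$ be the supremum, on the ball of radius $2$, of the polynomial form $\chi^{-1}d\chi$ with values in $\fw'/\fv$. We have $\|\Psi(0)\|\leq1$, and the group $W'/V$ is nilpotent. So $\sup\|\Psi\|\leq(T+\Sigma)^{O(1)}$, and (\ref{size}) gives $\Sigma\geq T^{cs}$ for large $s$, with $c>0$ independent of $s$.

By the Remez inequality, there is a coordinate direction $e$ such that $\chi^{-1}\partial_e\chi$ has norm at least $\Sigma/T$ modulo $\fv$, outside a set of volume $T^{-c'}$, where $c'>0$ is standard. Fix a small standard $\delta>0$, independent of $s$. By Fubini's theorem, there is a segment of length $\Sigma^{\delta-1}$ in the direction $e$, in which $\mathcal T$ has substantial density, and which contains a non-exceptional point $t_0$. Let $\xi_0\in\fw'$, orthogonal to $\fv$, represent $\chi^{-1}\partial_e\chi(t_0)$. Along the segment, the logarithmic derivative differs from $\xi_0$ by $O(\Sigma^\delta)$. Integrating in $W'/V$, we obtain
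\[
\chi(t_0+\tau e)=\chi(t_0)\exp(\tau\xi_0)v_\tau\epsilon_\tau,\qquad\|\epsilon_\tau-1\|\leq\Sigma^{2\delta-1}(T\Sigma^\delta)^{O(1)}\leq\Sigma^{-1/2},
\]
with $v_\tau\in V$ moderate and $\epsilon_\tau\in W'$.

Put $z':=z\chi(t_0)$ and $\xi:=\xi_0/\|\xi_0\|$. We now use (\ref{curve}), the equality $Z_2=Z_1^\flat$, and the fact that $\epsilon_\tau$ normalises $V$. They give an interval $J\ni0$, of length at least $\Sigma^\delta/T$, with the following property for all large $l$. For $g$ in a subset of substantial density of $\exp(J\xi)B_l^3$, we have $d(z'g,Z_0)\leq\Sigma^{-1/3}$.

Let $V':=\exp(\RR\xi)V$, and let $\nu$ be the image under $g\mapsto z'g$ of the normalised Haar measure on $\exp([-2|J|,2|J|]\xi)B_l^5$. For large $l$, this box contains the right translates of the previous one by all $\exp(\tau\xi)v$ with $|\tau|,\|v\|\leq|J|$. Hence $\nu$ shows that $Z_0$ is $V'$-thick at a level which tends to infinity with $s$. By overspill in $s$, there is a unit vector $\xi\in\fw'$, orthogonal to $\fv$, for which this holds at an infinite level. Then $Z_0$ is thick for the $\KK$-group with Lie algebra $\fv\oplus\KK\bar\xi$. This contradicts the maximality of $\bV$.
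\end{proof}

\section{The case of an $\fsl_2$-triple}\label{s7}

We call $Z\subset Y$ \emph{small} if it consists of Diophantine points and there is a test function $f\geq0$, with $f\geq1$ on $Z$ and $m(f)\leq T^{-c}$ for some standard $c>0$. Negligible neighbourhoods of small sets are small. If a Diophantine point exists, then $E$ lies in no proper $F$-ideal, so Proposition \ref{ergodic} applies.

\begin{prop}\label{triple}
If $E$ belongs to an $\fsl_2$-triple in $\fl(\KK)$, then no small set is $U$-thick.
\end{prop}

The proof occupies this section. Suppose that $Z_0$ is small and $U$-thick. Let $a\in\bL(\KK)$ be the image of $\mathrm{diag}(T^{-1},T)\in\SL_2$, so that $\Ad(a)E=T^{-2}E$. Let $\bV$, $\mu$, $Z$ and $n$ be as in Proposition \ref{shear}, with $n$ large. Let $f$ and $c$ show that $Z$ is small. Implied constants may depend on these objects, but not on $r$.

Given $r$, call $y$ \emph{good} if $ya^{-r}$ has a representative $x_y$ as in Corollary \ref{good}, satisfying (\ref{dioph}) for $\|\omega\|\leq T^r$. The points of $Za^{-r}$ are Diophantine. By Corollary \ref{good} and Lemma \ref{rec} (iii), all points of $Z$ outside a set of measure $O(T^{-\kappa/2})$ are good.

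\subsection{The group $V$ is not horospherical}
We first show that $\bV\neq\bW\cap\bL$, by the thickening argument of Margulis. Otherwise, let $y\in Z^\flat$ be good. The mean of $f$ over $yB_r=\Lambda x_yB_0a^r$ is substantial. Thicken $x_yB_0$ on the right by a ball of radius $T^{-n'}$ in $P^-\cap L$, where $n'$ depends on the Lipschitz constant of $f$. Right translation by $a^r$ does not expand this ball. We obtain a function $\phi\geq0$ of mean $1$, with $\|\phi\|_2,\|E\phi\|_2\leq T^{O(1)}$, such that $\langle\pi(a^r)f,\phi\rangle$ is substantial. On the other hand, by (\ref{cobound}),
\[
\langle\pi(a^r)f,\phi\rangle\leq m(f)+\|\Av_R^Ef-m(f)\|_2\|\phi\|_2+T^{-2r}\|f_1\|_2\|E\phi\|_2.
\]
By Proposition \ref{ergodic}, we can choose a moderate $R$, and then $r$, so that this is at most $T^{-c}+2/T$. This is a contradiction.

\subsection{The stabiliser of an orbit in the flag variety}
Choose a basis of $\fv$ whose least contracted components are linearly independent. These components span an $\Ad(a)$-invariant subalgebra $\fv_\infty\ni E$, and $\Ad(a^r)\fv$ is within $T^{O(1)-r}$ of $\fv_\infty$. Define $\varrho$ by $\det(\Ad(a)|\fv_\infty)=T^{-\varrho}$, and normalise $\vol B_0=1$. Then $\vol B_r=T^{\varrho r+O(1)}$.

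Let $\mathcal I$ be the space of polynomials of bounded degree which vanish on $\bV_\infty\bP^-$. We take the degree large enough for $\mathcal I$ to define the Zariski closure of this set. Let $\SL_N$ act on polynomials by left translation, let $\ell$ be the line $\wedge^{\dim\mathcal I}\mathcal I$, and let $\bM$ be its stabiliser in $\bL$. Then $\bM$ contains $a$ and $\bV_\infty$, and $\bM\cap\bW=\bV_\infty$. In particular, $\bM\neq\bL$.

Let $\fm_i$ be the eigenspace of $\Ad(a)$ in $\fm$ with eigenvalue $T^{-i}$. The map $(\ad E)^i:\fm_{-i}\to\fm_i$ is injective for $i>0$. Hence
\begin{equation}\label{entropy}
\sum_{i>0}i\dim\fm_{-i}\leq\sum_{i>0}i\dim\fm_i=\varrho.
\end{equation}

\begin{lem}\label{overlap}
Let $g\in L$. Suppose that, for $v$ in a subset of density $\theta>0$ of $B_r$, we have $gv=v'wp$, where $v'\in V$ and $p\in P^-$ are $r$-bounded and $w\in W$ has norm at most $T^{O(1)}$. Then $d(a^rga^{-r}\ell,\ell)\leq\theta^{-O(1)}T^{O(1)-r}$.
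\end{lem}

\begin{proof}
Put $g':=a^rga^{-r}$, and let $\phi\in\mathcal I$ have norm $1$. We have $\|w-1\|_r\leq T^{O(1)-r}$. So, for these $v$ and all bounded $p'\in P^-$, we have $|\phi(g'a^rva^{-r}p')|\leq T^{O(1)-r}$. By the Remez inequality, this extends to all of $B_r$, with an additional factor $\theta^{-O(1)}$. It then holds with $a^rva^{-r}$ replaced by any element of the unit ball of $V_\infty$. Restriction of polynomials to $\bV_\infty\bP^-$ is a linear map over $\KK$ with kernel $\mathcal I$. So $g'^{-1}\phi$ is within $\theta^{-O(1)}T^{O(1)-r}$ of $\mathcal I$, which proves the lemma.
\end{proof}

\subsection{Counting Bowen balls}
Let $\mathsf N(r)$ be the least number of sets $y\cB_r(n)$ which cover $Z$. It is moderate. We claim that, for every $s$ and all $r$ large in terms of $s$,
\begin{equation}\label{count}
\mathsf N(r+s)\leq T^{\varrho s+O(1)}\mathsf N(r),
\end{equation}
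where the implied constant does not depend on $s$.

Apply Proposition \ref{shear} to $\{g\in\cB_r(n):yg\in Z\}$. If $\dev_{r-n}(g_i^{-1}g)\leq1$, then (\ref{cell}) shows that Lemma \ref{overlap} applies to $g_i^{-1}g$, with $\theta\geq T^{-O(1)}$. By Lemma \ref{local} (i), $a^rg_i^{-1}ga^{-r}$ is within $T^{O(1)-r}$ of the unit ball of $\exp\fm$. By (\ref{entropy}), the set of $\zeta\in\fm$ with $\|\zeta\|_0,\|\zeta\|_s\leq T^{-n-2}$ has volume at least $T^{-\varrho s-O(1)}$. By packing, this unit ball is covered by $T^{\varrho s+O(1)}$ sets, any two elements $h,h'$ of one set satisfying $\|h^{-1}h'-1\|_s\leq T^{-n-1}$. For large $r$, two elements $g,g'$ attached to the same $g_i$ and the same set satisfy $\|g^{-1}g'-1\|_{r+s}\leq T^{-n}$. After a further subdivision into $O(1)$ parts, $g^{-1}g'\in\cB_{r+s}(n)$. This proves (\ref{count}).

Fix a small standard $\epsilon>0$, let $r$ be large in terms of $\epsilon$, and put $R:=T^{\epsilon r}$. By (\ref{count}), $\mathsf N(r)\leq RT^{\varrho r}$. From now on, we absorb factors $T^{O(1)}$ into $R$, and implied constants do not depend on $\epsilon$.

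\subsection{Concentration}
The lifts $\tilde z\in L$ of points of $Z$ with $\|\tilde za^{-r}\|\leq T^{O(1)}$ are covered by at most $R^2T^{\varrho r}$ \emph{boxes} $g\cB_r(n)$. For a good $y\in Z^\flat$, the returns $v$ of $y$ to $Z$ in $B_r$ have volume at least $T^{\varrho r}/R$, and each $x_ya^rv$ lies in a box. The $v$ corresponding to one box have volume $O(1)$. So there is a set $\mathcal S(y)$ of at least $R^{-2}T^{\varrho r}$ boxes, which account for disjoint sets of returns, each of volume at least $R^{-4}$.

By the Cauchy--Schwarz inequality, the mean of $|\mathcal S(y)\cap\mathcal S(y_0)|$ over pairs of good points of $Z^\flat$ is at least $R^{-6}T^{\varrho r}$. Hence there are a point $y_0$ and a set $Z'$ of good points, with $\mu(Z')\geq R^{-O(1)}$, such that each $y\in Z'$ shares at least $R^{-7}T^{\varrho r}$ boxes with $y_0$. Then Lemma \ref{overlap} applies to $g=a^{-r}x_{y_0}^{-1}x_ya^r$, with $\theta\geq R^{-O(1)}$. We conclude that
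\begin{equation}\label{concentrated}
d(x_y\ell,x_{y'}\ell)\leq R^{O(1)}T^{-r}\qquad\text{for all }y,y'\in Z'.
\end{equation}

\subsection{Closing}
Let $\rho$ be the standard integral representation of $\SL_N$ in which $\ell$ lies, and put $e:=(\dim\rho)^2$. Let $q$ be a large standard integer, chosen before $\epsilon$; implied constants do not depend on it. By Lemma \ref{rec} (i), there is $y\in Z'$ such that, for each $i\leq q^{e+1}$, the $t\in[-R^i,R^i]$ with $ya^{-r}u_t\in Z'a^{-r}$ have density at least $R^{-O(1)}$. Put $x:=x_y$. For such $t$,
\[
xu_t=\lambda_tx_{y'},\qquad y'\in Z',\quad\lambda_t\in\Lambda,\quad\|\lambda_t\|\leq R^{O(i)}.
\]
Since $U$ fixes $\ell$, (\ref{concentrated}) gives $d(\lambda_tx\ell,x\ell)\leq R^{O(i)}T^{-r}$.

Let $\mathcal A_i$ be the unital $\QQ$-algebra generated by the $\rho(\lambda_t)$ with $|t|\leq R^i$. It has a basis of words of length at most $e$, so its height is at most $R^{O(i)}$. These algebras increase with $i$, so $\mathcal A_i=\mathcal A_{qi}$ for some $i\leq q^e$. Let $w$ be a primitive integral vector in the top exterior power of $\mathcal A_i$, where $\SL_N$ acts on endomorphisms by left multiplication. Then $\lambda_tw=\pm w$, and so $\|u_{-t}x^{-1}w\|\leq R^{O(i)}$, for a set of $t\in[-R^{qi},R^{qi}]$ of density at least $R^{-O(1)}$. The Remez and Markov inequalities yield
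\[
\|(\Ad(x)E)\,w\|\leq R^{O(i)-qi}.
\]
The coordinates of $\xi\mapsto\xi w$ are integral linear forms of norm at most $R^{O(i)}$. If $q$ is large and $\epsilon$ is small, (\ref{dioph}) shows that they vanish on $\fl$. So $L$ fixes $w$, and $\rho(L)\subset\mathcal A_i\otimes\RR$.

Fix $g\in\bL(\KK)$, independent of $\epsilon$ and $r$, with $g\ell\neq\ell$. By Cramer's rule, $\rho(xgx^{-1})$ is a combination of the basis words with coefficients at most $R^{O(i)}$. Each word sends a unit vector of $x\ell$ to within $R^{O(i)}T^{-r}$ of $x\ell$. Hence
\[
d(g\ell,\ell)\leq R^{O(i)}T^{-r}\leq T^{-r/2},
\]
if $\epsilon$ is small in terms of $q$. This is false for large $r$, and Proposition \ref{triple} is proved.\qed

\section{The general case}\label{s8}

We prove Theorem \ref{flow}, for all $T$, by induction on $\dim\bL$. Throughout this section, we assume it in smaller dimensions.

\begin{prop}\label{general}
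For every nilpotent $E\in\fl(\KK)$ of norm $1$, no small set is $U$-thick.
\end{prop}

\begin{proof}
By Proposition \ref{triple}, we may assume that $E$ belongs to no $\fsl_2$-triple, so that $\bN\neq1$. Write $E=E_\bS+E_\bN$. If $E_\bS\neq0$, let $h\in\mathfrak s(\KK)$ be the semisimple element of a triple containing $E_\bS$. Otherwise put $h:=0$. Choose a $\KK$-basis in which $\fb:=\KK h+\KK E+\fn$ is upper triangular. Choose $a$ so that $\bW$ is the full group of upper unitriangular matrices.

Suppose that a small set is $U$-thick, and let $\bV$, $\mu$, $Z$ and $n$ be as in Proposition \ref{shear}. Let $\bC'\subset\bC$ be a non-trivial normal $F$-subgroup of $\bL$. Theorem \ref{flow} for $\bL/\bC'$ and Lemma \ref{rec} (iii) show that
\begin{equation}\label{base}
\int_Z\phi\,d\mu\leq2m(\phi)+1/T\qquad\text{for every $C'$-invariant test function $\phi\geq0$}.
\end{equation}

\emph{Step 1: we have $E_\bS\neq0$ and $\fv\cap\fc=0$.} We adapt Furstenberg's argument for skew products \cite{Fu}. Let $f$ and $c$ show that $Z$ is small. If $E_\bS=0$, then $\bL=\bN$; put $\xi:=E$, $\bC':=\bC$ and $f^*:=m(f)$. If $E_\bS\neq0$ and $\fv\cap\fc\neq0$, take a non-zero $\KK$-vector $\xi$ in this intersection, define $\bC'$ as in Lemma \ref{torus}, and put $f^*:=f^{C'}$. In both cases, $\xi$ commutes with $C'$, and $\|\Av^\xi_Rf-f^*\|_2\approx0$ for huge $R$.

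For moderate $R$, consider the $C'$-invariant test function
\[
\phi(\Lambda x):=\sup_{g\in C'}\Av^\xi_Rf(\Lambda gx)=\sup_{g\in C'}\Av^\xi_Rf(\Lambda xg).
\]
By Lemma \ref{heights}, the region $|y|>T^{n'}$ contributes at most $1/T$ to $m(\phi)$, for some $n'$. Outside this region, we may restrict $g$ in the last supremum to a moderate ball. Since $\xi$ commutes with $C'$, we may further restrict it, with an error of $1/T$, to a moderate finite set which does not depend on $R$. Hence $m(\phi)\leq T^{-c}+3/T$ for a suitable moderate $R$. But Lemma \ref{rec} (i) shows that $\Av^\xi_Rf$ is substantial on half of $Z$. This contradicts (\ref{base}).

\emph{Step 2: the normaliser $\fb'$ of $\fv$ in $\fb$ satisfies $\fb'+\fc=\fb$.} Suppose otherwise. Let $B^\circ$ and $C^\circ$ be the balls of radius $T^{-n-1}$ about $1$ in $\exp\fb$ and $C$. Let $\Omega$ be the $T^{-c_4r}$-neighbourhood of $Z$, where $c_4$ is a large constant. Fix $y\in Y$. If $b\in B^\circ C^\circ$ and $yb\in\Omega$, then $yg\in Z$ for some $g\in\cB_r(n)$ within $T^{O(1)-c_4r}$ of $b$. By Proposition \ref{shear}, these $b$ are covered by $T^{o(1)}$ sets $\{b:\dev_{r-n}(b_i^{-1}b)\leq2\}$.

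Suppose that $b\in\exp\fb$ is close to $1$ and $\dev_{r-n}(b)\leq2$. Write $b=wp$ with $p$ diagonal, so that $\Phi(bv)=\mathsf d(p)\varphi(bvb^{-1}w)$. By the Markov inequality, the derivative of this function at $v=1$ is $O(T^{n-r})$. So $d(\Ad(b)\fv,\fv)\leq T^{O(1)-r}$. By Lemma \ref{local} (i), $b$ is within $T^{O(1)-r}$ of the unit ball of $\exp\fb'$.

It follows that the $b\in B^\circ$ with $yb\in\Omega C^\circ$ lie within $T^{O(1)-r}$ of $T^{o(1)}$ local cosets of the proper subgroup with Lie algebra $\fb'+\fc$. So their density is at most $T^{O(1)-r}$. Integrating over $y$, we get $m(\Omega C^\circ)\leq T^{O(1)-r}$. The set $\Omega C$ is covered by $T^{O(1)}$ translates of $\Omega C^\circ$, so $m(\Omega C)\leq1/T$ for large $r$. This contradicts (\ref{base}) for the function $\phi:=\max(0,1-T^{c_4r}d(\cdot,ZC))$.

\emph{Step 3.} By Step 2, $\fn=(\fb'\cap\fn)+\fc$, so $\fv\cap\fn$ is an ideal of $\fn$. It meets the centre trivially, by Step 1, and so it is zero. By Step 2 again, $h+\zeta\in\fb'$ for some $\zeta\in\fc(\KK)$. Then
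\[
[h+\zeta,E]-2E\in\fv\cap\fn=0.
\]
After conjugating $h+\zeta$ and $E$ by an element of $\bC(\KK)$, we may assume that $[h,\zeta]=0$. Then $h$ is the semisimple part of $h+\zeta$, so $E_\bN$ has weight $2$ for $h$. In every $\fsl_2$-module, $E_\bS$ maps the weight $0$ space onto the weight $2$ space. So we can remove $E_\bN$ by successive conjugations of weight $0$, following the lower central series of $\fn$. Thus $E$ is conjugate to $E_\bS$, and it belongs to an $\fsl_2$-triple. This contradicts our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
We may assume that $\bL\neq1$, $\|E\|=1$ and $|f|\leq1$. Then $|I|$ is huge. Let $\nu$ be the probability measure on $Y$ carried by the trajectory, and suppose that $\nu(f)-m(f)$ is not negligible.

For each standard $n$, we have $\sup_I\|x_t^{-1}v\|\geq T^n$ for all non-fixed vectors of height at most $T^n$, in representations of dimension and degree at most $n$ and height at most $T^n$. By overspill, this holds for some infinite $n$. Replace $T$ by $T^{\lfloor\sqrt n\rfloor}$. The hypotheses are preserved, and $|\nu(f)-m(f)|$ is now substantial.

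Let $\bQ$ be the normal subgroup with Lie algebra $\fq$, as in Section \ref{s5}. Corollary \ref{good} gives a set $Z$, with $\nu(Z)\geq1-T^{-\kappa/2}$, whose points satisfy its conclusion (i). Choose a huge $\tau$ such that $\tau/|I|\approx0$ and $\exp(-tE)\exp(t\bar E)\approx1$ for $|t|\leq\tau$. Then $\nu(f)\approx\nu(\Av_R^{\bar E}f)$ for $R\leq\tau$.

Suppose that $\bQ\neq\bL$. For $\Lambda x\in Z$, the trajectory $\exp(t\Ad(x)\bar E)$, $|t|\leq\tau$, is generic in $\bQ$. By induction, $\Av_\tau^{\bar E}f\approx f^Q$ on $Z$. By induction applied to $\bL/\bQ$, we have $\nu(f^Q)\approx m(f)$. So $|\nu(f)-m(f)|\ll T^{-\kappa/2}$, which is a contradiction.

Suppose that $\bQ=\bL$. Then $Z$ consists of Diophantine points for $\bar E$. By Proposition \ref{ergodic}, there is a moderate $R$ such that the test function $\phi:=T|\Av_R^{\bar E}f-m(f)|$ has mean at most $1/T$. So $Z_0:=Z\cap\{\phi\geq1\}$ is small. But $\nu(Z_0)$ is substantial, so $\nu$ shows that $Z_0$ is thick for $\exp(\RR\bar E)$. This contradicts Proposition \ref{general}.
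\end{proof}

\section{The rate of convergence in $\Gamma\backslash G$}\label{s9}

We return to ordinary numbers. For subgroups $\bH\subset\bL$ of $\bG$ of type $\cH$, let $D_0(\bH,\bL)$ be the supremum of $|\mu_\bH(f)-\mu_\bL(f)|$ over the $1$-Lipschitz functions $f$ on $(\Gamma\cap L)\backslash L$ with $|f|\leq1$.

\begin{teo}\label{interior}
For each $\bL$, there is $A$ such that, for all $\bH\subset\bL$,
\[
D_0(\bH,\bL)\leq A\,\Ht(\bL)^A\,\Theta(\bH,\bL)^{-1/A}.
\]
If $\Gamma$ is a congruence subgroup, then $A$ can be chosen independently of $\bL$.
\end{teo}

\begin{proof}
Otherwise, for each $n$, the inequality with $A=n$ fails for some $\bH_n\subset\bL_n$ and some function $f_n$. Here either $\bL_n$ is constant or $\Gamma$ is a congruence subgroup. Put $T_n:=\lceil\Theta(\bH_n,\bL_n)^{1/n}\rceil$. Since $D_0\leq2$, we have $T_n\geq n\Ht(\bL_n)/2$. In the ultrapower, $T$ is infinite, $\bL$ is defined over $F$, and $\mu_\bH(f)-\mu_\bL(f)$ is not negligible. Moreover, $\Theta(\bH,\bL)$ is huge. So no proper $F$-subgroup $\bM$ of $\bL$ contains $\bH$, as we see by considering $\bM^\cH$.

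Replace $\bL$ by its simply connected cover, embedded over $F$, and $\bH$ by the identity component of its preimage. Let $\Lambda$ consist of the integral points which map into $\Gamma$. Either the pair $(\bL,\Lambda)$ can be taken standard, or $\Lambda$ is a congruence subgroup of moderate level. By Section \ref{sgap}, the pair is admissible.

Choose $E\in\mathfrak h$ as in Lemma \ref{periodic}. A vector over $F$ which is killed by $E$ is fixed by $\bH$, and hence by $\bL$. Fix an infinite bound for dimensions, degrees and heights. There are internally finitely many representations and vectors below this bound. So, if $\tau$ is large enough, the trajectory $\exp(tE)$, $0\leq t\leq\tau$, is generic. We can also arrange that the mean of $f$ along it is $\approx\mu_\bH(f)$. This contradicts Theorem \ref{flow}.
\end{proof}

\section{The rate of convergence in $\overline S$}\label{s10}

\subsection{Locating an orbit}
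The next statement is a uniform version of the main construction of \cite{DGUL}. We prove it by the convexity argument which underlies the canonical reduction of Behrend \cite{Be}.

\begin{prop}\label{position}
There are compact sets $\mathcal C_\bP\subset X(\bP)$, for $\bP\in\mathcal E$, with the following property. For every $\bH$ of type $\cH$ and every $x\in X$, there are $\bP\in\mathcal E$, $\gamma\in\Gamma$ and $h\in H$ such that $\gamma\bH\gamma^{-1}\subset\bP$ and $\gamma hx\in\mathcal C_\bP$.
\end{prop}

\begin{proof}
Let $\Delta$ be the set of simple $\QQ$-roots, and let $\fa_I$ be the common kernel of $I\subset\Delta$ in the Lie algebra of a maximal split torus. Let $\chi_\alpha$ be the character by which the standard maximal parabolic subgroup of type $\alpha$ acts on the top exterior power of its nilradical. The $\chi_\alpha$ are positive multiples of the fundamental weights \cite[Lemma 4.1]{DGU}.

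Write $x=gK$, and use a $K$-invariant norm. Let $\bP$ be parabolic of type $I$. For $\alpha\notin I$, let $v_{\bP,\alpha}$ be the primitive vector of the nilradical of the maximal parabolic subgroup of type $\alpha$ containing $\bP$. Define $\lambda_\bP\in\fa_I$ by
\[
\chi_\alpha(\lambda_\bP)=-\log\|g^{-1}v_{\bP,\alpha}\|\qquad(\alpha\notin I).
\]
If $\bQ\subset\bP$, then $\lambda_\bP$ is the orthogonal projection of $\lambda_\bQ$ to $\fa_I$. When $\lambda_\bP$ is dominant, the norms above are at most $1$, so this happens for only finitely many $\bP$. Among the $\bP\supset\bH$ with $\lambda_\bP$ dominant, which include $\bG$, choose one with $\|\lambda_\bP\|$ maximal. After translating by $\Gamma$, we have $\bP\in\mathcal E$. Write $x=[p,a]$. Then $\log a=\lambda_\bP+O(1)$, so $|a|$ is bounded.

Let $\bH\subset\bQ\subset\bP$, with $\bQ$ of type $I\setminus\{\beta\}$ for some $\beta\in I$. Consider the point of the dominant cone of $\fa_{I\setminus\{\beta\}}$ nearest to $\lambda_\bQ$. It is the projection of $\lambda_\bQ$ to the span of a face, so it equals $\lambda_{\bQ'}$ for some $\bQ'\supset\bQ$. By maximality and Pythagoras' theorem, $\lambda_\bP$ is at least as near. So $\lambda_\bP$ is the nearest point, and $\lambda_\bQ-\lambda_\bP$ pairs non-positively with the cone. In particular, $\chi_\beta(\lambda_\bQ)\leq\chi_\beta(\lambda_\bP)$. As $A_\bP$ acts on $p^{-1}v_{\bQ,\beta}$ by $\chi_\beta$, this means that
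\begin{equation}\label{semistable}
\|p^{-1}v_{\bQ,\beta}\|\gg1.
\end{equation}

Now apply \cite[Theorem 4.6]{DGU} to $\bH_\bP$. It states that the right translates of measures $\mu_\bH$ by elements $p$ form a relatively compact family of probability measures on $(\Gamma\cap H_\bP)\backslash H_\bP$, provided that (\ref{semistable}) holds uniformly for all such $\bQ$. (It is phrased there with functions $d_\beta$ attached to a Levi subgroup. These are comparable to fixed positive powers of ours, since both transform by positive multiples of one character, and there are finitely many $\bQ$ modulo $\Gamma\cap H_\bP$.) So $\gamma hp$ lies in a fixed compact set, for some $\gamma\in\Gamma\cap H_\bP$ and $h\in H$.
\end{proof}

\begin{lem}\label{absorb}
Let $\mathcal C\subset X(\bP)$ be compact, and let $A_1\geq1$. For all $y\in\mathcal C\cap X$ and $R\geq2$, there are $\bQ\supset\bP$ and $B\in[R,R^{O(1)}]$ such that $y=[p,a]$ in $X(\bQ)$, with $\|p\|\leq B$ and $|a|\leq B^{-A_1}$. The implied constant depends on $\mathcal C$ and $A_1$.
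\end{lem}

\begin{proof}
Write $y=[p_0,a_0]$ in $X(\bP)$, and let $c$ be large. For some $0\leq i\leq\dim A_\bP$, no simple root takes a value in $[R^{c^i},R^{c^{i+1}})$ on $a_0$. Define $\bQ$ by requiring that the roots with smaller values be trivial on $A_\bQ$. Write $a_0=a_1a$, with $a_1\in H_\bQ$ and $a\in A_\bQ$. Then $p:=p_0a_1$ has norm at most $R^{O(c^i)}$, and $|a|\leq R^{O(c^i)-c^{i+1}}$, with constants independent of $c$.
\end{proof}

\subsection{The upper bounds}

\begin{lem}\label{compare}
For each $\bP$, there is $A$ with the following property. Let $\bH\subset\bL\subset\bP$ be of type $\cH$, let $a\in\overline A_\bP$, and let $p,p'\in H_\bP$ have norm at most $B$, where $B\geq2$. Then
\[
D(\mu_{\bH,[p,a]},\mu_{\bL,p'x_\bP})\leq B^A\big(|a|+d(p,p')+D_0(\bH,\bL)\big)^{1/A}.
\]
\end{lem}

\begin{proof}
Denote the sum in brackets by $\epsilon$. Let $f$ be $1$-Lipschitz on $\overline S$; we may assume that it is bounded by the diameter. For $R\geq2$, let $\phi$ be an $O(1)$-Lipschitz cut-off on $(\Gamma\cap L)\backslash L$, equal to $1$ where $\sys\geq2/R$ and to $0$ where $\sys\leq1/R$. By Lemma \ref{periodic}, $1-\phi$ has mean $O(R^{-\kappa})$ for both $\mu_\bH$ and $\mu_\bL$. By Lemma \ref{distortion}, the function $l\mapsto\phi(l)f(lp'x_\bP)$ is $(RB)^{O(1)}$-Lipschitz. By the same lemma, it differs from $\phi(l)f([lp,a])$ by at most $(RB)^{O(1)}\epsilon$. So the distance is $\ll R^{-\kappa}+(RB)^{O(1)}\epsilon$. We take $R$ to be a small power of $1/\epsilon$.
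\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i), and of the upper bound in (ii)]
By Proposition \ref{position}, after extracting a subsequence, we have $\bH_n\subset\bP$ and $x_n\to x\in X(\bP)$, for a fixed $\bP$. Let $\bL\subset\bP$ be a group of type $\cH$, of least dimension, which contains infinitely many $\bH_n$. There are finitely many groups of bounded height, so $\Theta(\bH_n,\bL)\to\infty$ along this subsequence. This proves (i).

For (ii), let $x\in e(\bP)$, and let $\mathcal U$ be a small relatively compact neighbourhood of $x$ in $X(\bP)$. Let $x'\in Lx$ be nearest to $y$. We have $\mu_{\bL,x'}=\mu_{\bL,x}$. We can write $y=[p,a]$ and $x'=p'x_\bP$, with $p,p'$ bounded and $|a|+d(p,p')\ll d(y,Lx)$. Now apply Lemma \ref{compare} and Theorem \ref{interior}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Let $A_1$ be large. By Proposition \ref{position} and Lemma \ref{absorb}, we may assume that $\bH\subset\bP\in\mathcal E$ and $y=[p,a]$, with $\|p\|\leq B$, $|a|\leq B^{-A_1}$ and $T\leq B\leq T^{O(1)}$. Start with $\bL:=\bP^\cH$. As long as $\Theta(\bH,\bL)\leq(B\Ht(\bL))^{A_1}$, replace $\bL$ by a subgroup which realises the minimum. After at most $\dim\bG$ steps, we have
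\[
\Ht(\bL)\leq T^{O(1)},\qquad\Theta(\bH,\bL)>(B\Ht(\bL))^{A_1}.
\]
Theorem \ref{interior} and Lemma \ref{compare} now give (i).

There are $T^{O(1)}$ groups $\bL$ as in (i). By Lemma \ref{compare}, we may also restrict $p$ to a net with $T^{O(1)}$ elements. Finally, every homogeneous measure on $\overline S$ is a limit of homogeneous measures on $S$. Applying this with $3T$ in place of $T$, we obtain (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
Let $R\geq2$, and put $Y:=(\Gamma\cap L)\backslash L$. By Lemmas \ref{absorb} and \ref{distortion}, the map $Y\to\overline S$, $l\mapsto ly$, has derivative at most $R^{O(1)}$ where $\sys\geq1/R$, uniformly in $y$. So the region $\sys\geq2/R$ is covered by $R^{O(1)}$ balls, each of which maps into a $\Gamma$-translate of a fixed compact subset of $\overline X$. The part of this compact set in $X$ is covered by finitely many Siegel sets.

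Let $\Omega\subset Y$ be the preimage of a cube in $\RR^e$ under $l\mapsto\iota(ly)$. On each of our balls, $\Omega$ belongs to a fixed definable family. By the covering bound, the $\delta$-neighbourhood of its boundary there has measure $O(\delta)$. Hence $1_\Omega$ lies between two $O(1/\delta)$-Lipschitz functions whose means differ by $O(R^{-\kappa}+R^{O(1)}\delta)$. Choose $R$ and $1/\delta$ to be suitable powers of $\Theta(\bH,\bL)$. By Theorem \ref{interior}, the two measures differ on every cube by at most a constant times a negative power of $\Theta(\bH,\bL)$. We conclude by covering $\iota(S)$ with a grid of small cubes.
\end{proof}

\subsection{The lower bound}

\begin{proof}[End of the proof of Theorem \ref{main}]
Keep the notation of the first part of the proof. Put $\mathcal O:=Lx$, $\Theta:=\Theta(\bH,\bL)$ and $D:=D(\mu_{\bH,y},\mu_{\bL,x})$. Fix a relatively compact ball $\mathcal V$ about $x$ in $X(\bP)$.

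Let $\bM\subset\bL$ be of type $\cH$. If $\gamma hx'\in\mathcal V$, with $\gamma\in\Gamma$ and $h\in M$, then $\gamma\in\bP(\QQ)$ and $\gamma h$ is bounded. So $\|\gamma w_\bM\|\ll\|w_\bM\|$. By (\ref{chev}), the number of translates $\gamma Mx'$ which meet $\mathcal V$ is $\ll\Ht(\bM)^{O(1)}$. In particular, only finitely many translates of $\mathcal O$ meet $\mathcal V$.

If $\Theta<\infty$, let $\bM$ realise it. Then $\dim Mx'<\dim\mathcal O$. Indeed, otherwise $Mx'=\mathcal O$, so that $L/M$ is compact. The orbit $Lw_\bM$ would then be bounded, all unipotent elements of $L$ would fix $w_\bM$, and we would have $\bM=\bL$. By the covering bound, the $\delta$-neighbourhood of $\Gamma Mx'\cap\mathcal V$ has $\mu_{\bL,x}$-measure $\ll\Theta^{O(1)}\delta$. Testing against the distance to $\Gamma Mx'$, we obtain
\begin{equation}\label{lowerone}
D(\mu_{\bH,x'},\mu_{\bL,x})\gg\Theta^{-O(1)}.
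\end{equation}

Distinct translates of $\mathcal O$ meet in sets of smaller dimension. So $\Gamma\mathcal O$ coincides with $\mathcal O$ near some point $l_0x\in\mathcal V$. If $\mathcal U$ is small and $l$ lies in a small neighbourhood of $l_0$, then $d(ly,\Gamma\mathcal O)=d(ly,\mathcal O)\gg d(y,\mathcal O)$. By Theorem \ref{interior}, the image of this neighbourhood has $\mu_\bH$-measure $\gg1$ once $\Theta$ exceeds some $\Theta_0$. Testing against the distance to $\Gamma\mathcal O$, we obtain
\begin{equation}\label{lowertwo}
D\gg d(y,\mathcal O)\qquad\text{if }\Theta\geq\Theta_0.
\end{equation}

Finally, Lemma \ref{compare} gives $D(\mu_{\bH,y},\mu_{\bH,x'})\leq A\,d(y,\mathcal O)^{1/A}$. If this is less than half of the bound in (\ref{lowerone}), then $D\gg\Theta^{-O(1)}+d(y,\mathcal O)$. Otherwise $d(y,\mathcal O)\gg\Theta^{-O(1)}$. For small $\mathcal U$, this forces $\Theta\geq\Theta_0$, and (\ref{lowertwo}) gives the same conclusion.
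\end{proof}

\end{document}
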